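\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tot}{\mathrm{Tot}\,}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\colim}{\mathrm{colim}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\mm}{/\!\!/}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\qed}{\hfill $\Box$ \medskip}

\begin{document}

\title{\textbf{\'Etale morphisms of commutative $\mathbb{S}$-algebras\\ and \'etale descent in $K$-theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
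To\"en and Vezzosi call a morphism of commutative $\mathbb{S}$-algebras \textit{\'etale} when it is finitely presented and its cotangent complex vanishes. They raised the prospect of a Thomason style descent theorem for the resulting topology.

We determine the structure of these morphisms at every chromatic height $n\geq 1$. Over an algebraically closed Lubin--Tate theory, the $T(n)$-localizations of \'etale algebras are exactly the cochain algebras of $n$-truncated $\pi$-finite $p$-spaces. Over an arbitrary base they take this form after a finite stratification and a higher Galois extension.

We deduce that $T(n+1)$-localized algebraic $K$-theory satisfies descent for every \'etale covering of a commutative $\mathbb{S}$-algebra of height at most $n$. No flatness, connectivity or noetherian hypothesis is made.
\end{abstract}

\textsf{MSC-class:} 19D10; 55P43; 55P60; 14F20.

\tableofcontents

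\begin{section}{Introduction}

In the last section of \cite{TV}, B. To\"en and G. Vezzosi define an \'etale topology on the category of all commutative $\mathbb{S}$-algebras. They propose it as a starting point for localization techniques in the $K$-theory of ring spectra, beginning with an analog of Thomason's descent theorem. In this paper we prove such a theorem at every positive chromatic height. Most of the work consists in finding out what their \'etale morphisms are.

\begin{center}\textbf{The classical picture}\end{center}

Our results follow the three parts of this classical statement.

\begin{thm}\label{classical}
Let $A\to B$ be an \'etale morphism of ordinary commutative rings.
\begin{enumerate}
\item If $A$ is an algebraically closed field, then $B\simeq A^{X}$ for a finite set $X$.
\item In general $\Spec A$ has a finite stratification such that, over each stratum, $B$ takes this form after a finite Galois extension.
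\item If $A\to B$ is a covering, then $L_{T(1)}K$ satisfies descent along it.
\end{enumerate}
\end{thm}

Part (3) is due to Thomason \cite{Th1}, and to \cite{CMNN1} in this generality. Parts (1) and (2), together with the localization sequence, reduce it to Galois descent with supports.

\begin{center}\textbf{\'Etale morphisms of $\mathbb{S}$-algebras}\end{center}

Following \cite[Def. 5.2.3, 5.2.10]{TV}, a morphism $A\to B$ of commutative $\mathbb{S}$-algebras is \textit{\'etale} if $B$ is a compact commutative $A$-algebra whose topological cotangent complex vanishes. An \textit{\'etale covering} is a finite family of \'etale morphisms whose base change functors are jointly conservative.

Such morphisms need not be flat, and they are not controlled by $\pi_{0}$. An example of Mandell \cite[Rem. 5.2.4]{TV} shows that their spaces of points need not even be discrete. Our first theorem says which spaces occur at a given height.

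Fix a prime $p$ and an integer $n\geq 1$. An \textit{$n$-finite $p$-space} is an $n$-truncated space with finitely many components whose homotopy groups are finite $p$-groups. The role of algebraically closed fields is played by the height $n$ Lubin--Tate theories $E(L)$, with $L$ algebraically closed.

\begin{thm}\emph{(Thm. \ref{point} and Cor. \ref{restrict})}\label{introA}
The $T(n)$-localizations of the \'etale $E(L)$-algebras are exactly the cochain algebras $E(L)^{X}$ of $n$-finite $p$-spaces $X$.
\end{thm}

Thus the localized small \'etale site of a geometric point is the $\infty$-category of $n$-finite $p$-spaces. It is an $S$-site in the sense of \cite{TV} which is not an ordinary site.

For a general base, we stratify by supports of perfect modules and complete along the strata (see \S\ref{formal}).

\begin{thm}\emph{(Thm. \ref{structure})}\label{introB}
Let $A\to B$ be any \'etale morphism of commutative $\mathbb{S}$-algebras. Then $L_{T(n)}A$ has a finite stratification with the following property. For each stratum $S$ there are an $n$-finite $p$-space $X$, a Galois extension $A_{S}\to T$ with group $\mathrm{Aut}(X)$, and an equivalence
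$$T\otimes_{A_{S}}B_{S}\simeq T^{X}.$$
\end{thm}

The main difficulty is that a ring spectrum can have non-zero idempotent ideals which vanish at all of its points. We exclude them by a form of Nakayama's lemma (Theorem \ref{nakayama}). Its proof uses the fact that an \'etale algebra is already finitely presented over the operad $\mathbb{E}_{m}$ for some finite $m$, where many more quotient rings are available.

\begin{center}\textbf{\'Etale descent}\end{center}

\begin{thm}\emph{(Thm. \ref{descent})}\label{introC}
Let $A$ be a commutative $\mathbb{S}$-algebra with $T(n+1)\otimes A=0$, let $\{A\to B_{i}\}$ be an \'etale covering, and set $B=\prod_{i}B_{i}$. Then
$$L_{T(n+1)}K(A)\longrightarrow \Tot L_{T(n+1)}K(B^{\otimes_{A}(\bullet+1)})$$
is an equivalence. The same holds with $K(n+1)$ in place of $T(n+1)$.
\end{thm}

This is a statement about \v{C}ech descent. We do not claim hyperdescent, which is known to fail for $L_{T(n+1)}K$ along the cyclotomic tower \cite{BHLS,BMCSY}. Nor do we address the Quillen--Lichtenbaum problem also mentioned in \cite{TV}.

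\begin{center}\textbf{Organization of the paper}\end{center}

\textsf{Section 2} introduces points, supports and stratifications. In \textsf{Section 3} we prove that \'etale algebras are truncated and are stable under Galois quotients. \textsf{Section 4} contains two criteria which pass from points to rings. The structure theorems are proved in \textsf{Section 5} and the descent theorem in \textsf{Section 6}.

\begin{center}\textbf{Related works}\end{center}

Theorem \ref{introC} was known for \textit{flat} \'etale coverings \cite{CMNN1,CM}. For Galois extensions in the sense of \cite{Ro}, descent is a conjecture of Ausoni and Rognes \cite{AR}. It was proved for finite $p$-groups in \cite{CMNN2}, and for $\pi$-finite $p$-groups in \cite{BMCSY}; we use the latter result. The case of all finite groups has been announced by R. Burklund and D. Clausen (see \cite[Rem. 3.30]{Ji}), and we claim no priority for it. We need a version with supports, which we prove in Section 6 by an argument modeled on Thomason's concentration theorem \cite{Th2}. What is new here is the structure of general \'etale morphisms and descent for general coverings.

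Theorem \ref{introA} is a finite height relative of Mandell's theorem \cite{Ma}. Full faithfulness of $X\mapsto E(L)^{X}$ was known from \cite{HL,BSY}; we identify the essential image.

Our points come from the chromatic Nullstellensatz \cite{BSY}, and Section 4 follows the small object argument of that paper. We also rely on Burklund's $\mathbb{E}_{m}$-quotients \cite{Bu}, on J. Smith's idempotents, and on the vanishing lines of Hopkins and Smith \cite{HS,Rav}. The use of periodic self maps in Proposition \ref{trunc} is in the spirit of Bousfield and Kuhn (see \cite{Ku}). Proposition \ref{galfin} combines an argument of To\"en \cite{To} with results of Ramzi \cite{Ra1} and with higher Kummer theory \cite{BCSY,Ke}. Related continuity results are in \cite{Ra2}, which also reports unpublished work of Burklund, Schlank and Yuan on the continuity of strict Picard spectra.

\medskip

\noindent\textbf{Notations and conventions.}
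We use $\infty$-categories as in \cite{HA}. \textit{Rings} and \textit{algebras} are $\mathbb{E}_{\infty}$ unless otherwise stated. We write $C^{X}$ for cochains on a space $X$, even when $X$ is a group, and $C^{hG}$ for fixed points. A functor is \textit{finitary} if it preserves filtered colimits. A group is \textit{admissible} if its underlying space is an $n$-finite $p$-space; its $\pi_{0}$ may be any finite group.

Using \cite{HS}, we fix $r\gg 0$ and finite pointed complexes $V_{0}=S^{r},V_{1},\dots,V_{n+1}$. Here $V_{i+1}$ is the cofiber of a $v_{i}$-self map $\Sigma^{d_{i}}V_{i}\to V_{i}$, with $v_{0}=p$. We set $V=\Sigma^{\infty}V_{n}$.

For a perfect $\overline{\mathbb{F}}_{p}$-algebra $R$ we write $E(R)$ for its Lubin--Tate theory, and we put $E=E(\overline{\mathbb{F}}_{p})$ and $\m=(p,u_{1},\dots,u_{n-1})$. The quotient $\kappa(R)=E(R)/\m$ is an associative algebra with homotopy groups $R[u^{\pm 1}]$. The letter $L$ denotes an algebraically closed field over $\overline{\mathbb{F}}_{p}$. Finally, $A\mm y$ is the algebra obtained from $A$ by freely adjoining a nullhomotopy of $y\in\pi_{*}A$.

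\end{section}

\begin{section}{Formal rings and their points}

In this section we recall some results from chromatic homotopy theory, and use them to set up the geometry of points and strata.

\begin{subsection}{Review}\label{review}

Let $E\{z\}$ be the free $T(n)$-local $E$-algebra on a class of degree $0$. Its weight components are finite free $E$-modules, and $\pi_{0}E\{z\}$ is a completed polynomial ring on countably many generators \cite{St}.

\begin{thm}\emph{(\cite{BSY})}\label{null}
\begin{enumerate}
\item The functor $R\mapsto E(R)$, with values in $T(n)$-local $E$-algebras, is fully faithful and preserves colimits and products. Its image consists of those $C$ for which $C/\m$ is even with perfect $\pi_{0}$.
\item Every non-zero compact $T(n)$-local $E(L)$-algebra maps to $E(L)$.
\item A compact $T(n)$-local module over a $T(n)$-local ring $A$ is zero if its base change along every morphism $A\to E(L)$ is zero.
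\item There is a morphism $g:E\{z\}\to E(R_{0})$ which induces the perfection map on $\pi_{0}/\m$. Let $f$ be the morphism $E[t]\to E[t^{\pm 1}]\times E$ given by $t\mapsto (t,0)$. A $T(n)$-local $E$-algebra is even and has the extension property along $f$ and $g$ if and only if it is $E(R)$ with $R$ of Krull dimension zero.
\end{enumerate}
\end{thm}

\begin{thm}\emph{(\cite[Thm. 1.5]{Bu})}\label{burklund}
Let $J\to\mathbf{1}$ be a morphism in a stably symmetric monoidal $\infty$-category. If its cofiber has a right unital multiplication, then $\mathbf{1}/J^{\otimes(m+1)}$ has the structure of an $\mathbb{E}_{m}$-algebra.
\end{thm}

In a presentably symmetric monoidal $T(n)$-local $\infty$-category, limits and colimits over a $\pi$-finite space agree \cite{CSY}. Such limits therefore commute with tensor products.

For a $\pi$-finite group $G$, a \textit{$G$-Galois extension} of an algebra $C$ is a $C$-algebra $T$ with $G$-action such that $C\to T^{hG}$ and $T\otimes_{C}T\to T^{G}$ are equivalences. By the previous remark this notion is stable under base change, and $-\otimes_{C}T$ and $(-)^{hG}$ are inverse equivalences between $\Mod_{C}$ and $\Mod_{T}^{hG}$. In particular $T$ is faithful and dualizable. If $X$ is a connected $n$-finite $p$-space, then $C^{X}\to C$ is $\Omega X$-Galois \cite[Thm. B]{BCSY}.

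\end{subsection}

\begin{subsection}{Formal rings and stratifications}\label{formal}

\begin{df}
A \emph{formal ring} is a $T(n)$-local ring $A$, together with a compact $T(n)$-local $A$-module $P$, such that $A$ is $P$-complete (i.e. Bousfield local with respect to $P$). We write $\C_{A}$ for the $\infty$-category of $P$-complete $A$-modules with the completed tensor product.
\end{df}

The $\infty$-category $\C_{A}$ is compactly generated. Its compact objects form the thick subcategory $\C_{A}^{\omega}\subset\Perf(A)$ generated by $P$. An \textit{$A$-algebra} will mean an algebra $B$ in $\C_{A}$; it is a formal ring for the module $B\otimes P$. A $T(n)$-local ring $A$ is regarded as a formal ring with $P=A\otimes V$.

A \textit{point} of $A$ is a morphism $x:A\to E_{x}=E(L)$ such that the base change $P_{x}$ is non-zero. Then $E_{x}$ is an $A$-algebra. For a perfect module $M$, let $d_{x}(M)$ be the $L$-dimension of $(\pi_{0}\oplus\pi_{1})(\kappa(L)\otimes_{A}M)$. The \textit{support} of $M$ consists of the points with $d_{x}(M)\neq 0$.

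We write $|A|$ for the set of points, two of them being identified when they lie in the supports of the same compact objects. A subset of $|A|$ is \textit{constructible} if it is a finite Boolean combination of supports of compact objects.

By Theorem \ref{null} (3), a compact object with empty support is zero, and a non-zero algebra has a point. Let $A[Q^{-1}]$ denote the finite localization which kills a compact object $Q$. Applying the same remark to it, we see that $\supp P'\subset\supp Q$ implies that $P'$ lies in the thick subcategory generated by $Q$.

For a locally closed set $S=\supp P'\setminus\supp Q$, let $A_{S}$ be the formal ring obtained by completing $A[Q^{-1}]$ at $P'$. Its points are the points of $S$. Restriction $M\mapsto M_{S}$ is a symmetric monoidal localization $\C_{A}\to\C_{A_{S}}$.

A \textit{stratification} is a sequence $P=P_{0},P_{1},\dots,P_{l}=0$ of compact objects with decreasing supports. Its \textit{strata} are the sets $S_{i}=\supp P_{i}\setminus\supp P_{i+1}$. There are localization sequences
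\begin{equation}\label{loc}
\mathrm{thick}(P_{i+1})\longrightarrow\mathrm{thick}(P_{i})\longrightarrow\C_{A_{S_{i}}}^{\omega},
\end{equation}
and restriction to the strata is jointly conservative. Any finite family of constructible sets consists of unions of strata for a suitable stratification.

The unit of $\C_{A}$ is not compact in general, and we get around this as follows. Theorem \ref{burklund}, applied to the fiber of $A\to P\otimes P^{\vee}$, gives for any $m$ a compact $\mathbb{E}_{m+1}$-algebra $D$ with full support. Tensoring with $D$ is conservative and preserves limits. So for every $\mathbb{E}_{m}$-algebra $C$ in $\C_{A}$ we have
\begin{equation}\label{tot}
C\simeq\Tot (C\otimes D^{\otimes(\bullet+1)}).
\end{equation}
By the Barr--Beck--Lurie theorem, the same holds for the $\infty$-categories of modules. Each functor $-\otimes D^{\otimes j}$, $j\geq 1$, sends filtered colimits in $\C_{A}$ to filtered colimits of \textit{spectra}. We will combine this with the following fact: a totalization of finitary functors with values in $N$-truncated spaces, $N$ being fixed, is finitary.

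\end{subsection}

\begin{subsection}{Constructible sets}

\begin{prop}\label{smith}
For two points $x$ and $y$ of a formal ring $A$, the following are equivalent.
\begin{enumerate}
\item They have the same class in $|A|$.
\item One has $d_{x}(M)=d_{y}(M)$ for every perfect module $M$.
\item One has $E_{x}\otimes_{A}E_{y}\neq 0$.
\end{enumerate}
\end{prop}

\pf If (3) holds, a point of the tensor product is a common extension of $x$ and $y$. This gives (1).

Suppose that (3) fails, and write $E_{y}/\m$ as a filtered colimit of perfect modules $N$ under $A$. For some $N$ the morphism $A\to N$ vanishes after tensoring with $E_{x}/\m$. It never vanishes after tensoring with $E_{y}/\m$. Thus $d_{x}(N/A)=d_{x}(N)+1$ and $d_{y}(N/A)=d_{y}(N)-1$, so (2) fails.

Suppose finally that $d=d_{x}(M)<d'=d_{y}(M)$. We use Smith's idempotents \cite[App. C]{Rav}. Choose $q$ with $pd<(p-1)q\leq pd'$, and consider the partition
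$$\lambda=((p-1)q,\,(p-1)(q-1),\dots,p-1)$$
of an integer $k$. Its hook lengths are prime to $p$, so its Young symmetrizer gives an idempotent $e\in\mathbb{Z}_{(p)}[\Sigma_{k}]$. Let $H$ be a super vector space of dimension $(a|a)$. The rank of $e$ on $H^{\otimes k}$ can be computed in characteristic zero. By \cite{BR} it is non-zero exactly when $\lambda_{a+1}\leq a$, that is, when $(p-1)q\leq pa$.

Put $N=M\oplus\Sigma M$. At any point, write $\kappa=\kappa(L)$ and $H=\pi_{*}(\kappa\otimes N)$. The product $\mu:\kappa^{\otimes k}\to\kappa$ identifies $H^{\otimes k}$ with $\pi_{*}(\kappa\otimes N^{\otimes k})$. This need not be equivariant, since $\kappa$ need not be commutative.

Let $\Lambda\subset\pi_{*}\mathrm{End}_{E(L)}(\kappa)$ be the ideal of morphisms killing the unit. It is nilpotent, because these morphisms vanish on homotopy groups and $\kappa$ has finitely many cells. For $\sigma\in\Sigma_{k}$, the difference $\mu\sigma-\mu$ kills the unit. By the K\"unneth formula it is a linear combination of morphisms $\mu\circ(a_{1}\otimes\dots\otimes a_{k})$ with some $a_{i}\in\Lambda$. So $\sigma$ acts by the signed permutation on the associated graded of the $\Lambda$-adic filtration of $H^{\otimes k}$. The rank of an idempotent can be computed on the associated graded. Hence $P\otimes eN^{\otimes k}$ vanishes at $x$ and not at $y$, and (1) fails. \qed

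Given points $x_{i}:A\to E(L_{i})$ and an ultrafilter $\mathcal{U}$, Theorem \ref{null} (1) gives a point $x_{\mathcal{U}}$ with values in $E(\prod_{\mathcal{U}}L_{i})$. For a compact module $Q$, the group $\pi_{*}Q_{x_{\mathcal{U}}}$ is the ultraproduct of the $\pi_{*}Q_{x_{i}}$. So the constructible sets are the clopen sets of a compact Hausdorff topology on $|A|$, in which $x_{\mathcal{U}}$ is the limit of the $x_{i}$. A subset $W$ is therefore constructible if and only if one always has
\begin{equation}\label{los}
x_{\mathcal{U}}\in W\quad\Longleftrightarrow\quad x_{i}\in W\text{ for $\mathcal{U}$-almost all }i.
\end{equation}
For $A=E(R)$ we recover $\Spec R$ with its usual constructible sets.

If $B$ is a compact $A$-algebra, then $\Map(B,E_{x_{\mathcal{U}}})$ is the ultraproduct of the spaces $\Map(B,E_{x_{i}})$. By Theorem \ref{null} (2) and (\ref{los}), the set $\supp B=\{x\mid B_{x}\neq 0\}$ is constructible.

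\begin{lem}\label{val}
Let $O$ be a perfect valuation ring over $\overline{\mathbb{F}}_{p}$, with generic point $\eta$ and closed point $s$, and let $M$ be a perfect $E(O)$-module. Then $d_{s}(M)\geq d_{\eta}(M)$, with equality only if the homotopy groups of $\kappa(O)\otimes M$ are free over $O$.
\end{lem}

\pf Since $O$ is coherent, these groups are finitely presented. They are therefore finite sums of copies of $O$ and of non-zero torsion modules $O/a$. A free summand contributes $1$ to both numbers. By the universal coefficient sequence, a torsion summand contributes $2$ to $d_{s}$ and $0$ to $d_{\eta}$. \qed

\end{subsection}
\end{section}

\begin{section}{\'Etale algebras}

We first show that, at finite height, the vanishing of the cotangent complex is a truncation condition. We then use this to show that the class of \'etale algebras is stable under completion and under Galois quotients.

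\begin{subsection}{Truncation}

In this subsection $\C$ is either $\C_{A}$ for a formal ring $A$, or the $\infty$-category of all modules over an $L_{n}^{f}$-local ring $A$. We write $Y_{B}=\Map(B,-)$ for the functor of points of an algebra.

\begin{df}
An algebra $B$ in $\C$ is \emph{\'etale} if it is compact and its cotangent complex $\mathbb{L}_{B}$ vanishes in $\C$. It is \emph{$k$-truncated} if $Y_{B}$ takes values in $k$-truncated spaces, that is, if $S^{k+1}\otimes B\simeq B$.
\end{df}

In the second case this is the notion of \'etale algebra of \cite{TV}. The $(-1)$-truncated algebras are the idempotent ones. \'Etale algebras are stable under base change, finite colimits and finite products, and a morphism between \'etale algebras is \'etale.

\begin{prop}\label{trunc}
A compact algebra is \'etale if and only if it is $k$-truncated for some $k$.
\end{prop}

\pf If $B$ is $k$-truncated, then so is the space of derivations $\Map_{B}(\mathbb{L}_{B},M)$ for every $M$. Taking $M=\Sigma^{k+2}\mathbb{L}_{B}$ gives $\mathbb{L}_{B}=0$.

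Conversely, let $B$ be \'etale, and fix an algebra $C$ and a base point of $Y=Y_{B}(C)$. For a finite pointed complex $U$, the space $\Map_{*}(U,Y)$ is the space of lifts of the base point to $C^{U}$. It is contractible for $U=V_{n+1}$, since then $C^{U}\simeq C$.

Assume that it is contractible for $\Sigma^{j}V_{i+1}$, and put $U=\Sigma^{j+1}V_{i}$. Then $v_{i}$ induces equivalences
$$\Map_{*}(U,Y)\simeq\Map_{*}(\Sigma^{d_{i}}U,Y)\simeq\Map_{*}(\Sigma^{2d_{i}}U,Y)\simeq\cdots.$$
As $B$ is compact, $\Map_{*}(U,Y)$ is the space of lifts to $C'=\colim_{l}\,C^{\Sigma^{ld_{i}}U}$.

We claim that $C'$ is a trivial square-zero extension of $C$. For $i>0$ it is its own $d_{i}$-fold loop object among augmented $C$-algebras. It is thus an infinite loop object, and \cite[\S 7.3.4]{HA} applies. For $i=0$ its augmentation ideal is obtained by tensoring $C$ with a non-unital algebra whose homotopy is $\mathbb{Q}$ in a single negative degree, and such an algebra is trivial.

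Since $\mathbb{L}_{B}=0$, the space of lifts is contractible. By descending induction on $i$, so is $\Omega^{r+n+1}Y$. \qed

\begin{prop}\label{model}
Let $B$ be compact and $k$-truncated. For $m\gg 0$ there is a compact $\mathbb{E}_{m}$-algebra $B_{m}$ such that $\Map_{\mathbb{E}_{m}}(B_{m},-)$ has $k$-truncated values and restricts to $Y_{B}$ on commutative algebras. If $B$ is idempotent, then $B_{m}\simeq B$.
\end{prop}

\pf The $\infty$-category of algebras is the limit of the compactly generated $\infty$-categories of $\mathbb{E}_{m}$-algebras, along finitary right adjoints. Its compact objects are therefore the filtered colimit of the $\infty$-categories of compact $\mathbb{E}_{m}$-algebras, along the left adjoints. These left adjoints commute with $S^{k+1}\otimes-$. So both $B$ and the equivalence $S^{k+1}\otimes B\to B$ descend to a finite stage.

If $k=-1$, the two morphisms $B_{m}\rightrightarrows B_{m}\otimes B_{m}$ are homotopic, so $B_{m}$ is idempotent. It is then uniquely commutative, and corepresents $Y_{B}$. \qed

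\begin{cor}\label{restrict}
\begin{enumerate}
\item If $A\to B$ is \'etale in the sense of \cite{TV}, then $L_{T(n)}B$ is \'etale over the formal ring $L_{T(n)}A$. When $A$ is $T(n)$-local, every \'etale algebra in $\C_{A}$ arises in this way.
\item If $B$ is \'etale over a formal ring $A$, then $B_{S}$ is \'etale over $A_{S}$ for every locally closed $S$.
\end{enumerate}
\end{cor}

\pf In (1) we first change the base to $L_{n}^{f}A$. In both cases the only issue is compactness. For an algebra $C$ in the completed category, (\ref{tot}) gives
$$Y_{B}(C)\simeq\Tot\Map_{\mathbb{E}_{m}}(B_{m},C\otimes D^{\otimes(\bullet+1)}).$$
This is a totalization of finitary functors with $k$-truncated values, so it is finitary.

For the converse in (1), let $B$ be \'etale in $\C_{A}$, and set $B'=B\times_{L_{n-1}^{f}B}L_{n-1}^{f}A$. The fracture square gives $Y_{B'}(C)\simeq Y_{B}(L_{T(n)}C)$ for every ring $C$ under $A$. So $B'$ is compact and truncated, and it localizes to $B$. \qed

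\end{subsection}

\begin{subsection}{Galois quotients}

From now on $A$ is a formal ring. Let $\Gal_{G}(C)$ be the space of $G$-Galois extensions of an $A$-algebra $C$.

\begin{prop}\label{galfin}
If $G$ is finite, or is $K(\mathbb{Z}/p,k)$ with $1\leq k\leq n$, then $\Gal_{G}$ is finitary and has uniformly truncated values.
\end{prop}

\pf \textsf{Case 1: $G=K(\mathbb{Z}/p,k)$.} By descent along the cyclotomic $\mathbb{F}_{p}^{\times}$-Galois extension, we may assume that $A$ has a primitive $p$-th root of unity of height $n$. Higher Kummer theory (\cite[Thm. D]{Ke}, based on \cite{BCSY}) then gives
$$\Gal_{G}(C)\simeq\Map(\Sigma^{n-k}H\mathbb{F}_{p},\mathrm{pic}(C)),$$
where $\mathrm{pic}(C)$ is the Picard spectrum of $\C_{C}$.

The functor $\Psi(C)=\Map_{*}(V_{n+1},B^{r}\mathrm{Pic}(C))$ is defined on $\mathbb{E}_{r+2}$-algebras, and its values are loop spaces. They are uniformly truncated, because
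$$\Omega^{r+2}\Psi(C)\simeq\Map_{*}(V_{n+1},\Omega^{\infty+1}C)\simeq *.$$
The functor $\Psi$ preserves the totalization (\ref{tot}), since $\mathrm{Pic}$ does and $V_{n+1}$ is $r$-connective. Each $\Psi(-\otimes D^{\otimes j})$ is finitary, since invertible modules over a ring spectrum are perfect. Hence $\Psi$ is finitary.

For commutative $C$ we have $\Psi(C)=\Map(U,\mathrm{pic}(C))$, with $U=\Sigma^{\infty-r}V_{n+1}$. By the truncation bound, $\Map(U\otimes M,\mathrm{pic}(-))$ is then finitary and uniformly truncated for every connective spectrum $M$ of finite type. We conclude because $M=\Sigma^{n-k}H\mathbb{F}_{p}$ is a retract of $U\otimes M$.

\medskip

\textsf{Case 2: $G$ is finite.} For an $\mathbb{E}_{m}$-algebra $C$ with $m\geq 4$, let $\mathrm{Sep}(C)$ be the space of dualizable associative $C$-algebras $R$ which are separable and homotopy commutative.

Let $J$ be the fiber of $R\otimes_{C}R\to R$. The last two conditions amount to the vanishing of the objects of bimodule morphisms from $R$ to $J$ and from $J$ to $R$. Indeed, the first vanishing splits the multiplication, and the second says that $R$ is its own center. Conversely, a central separability idempotent gives both vanishings. These conditions can be checked after tensoring with $D$, so $\mathrm{Sep}$ preserves (\ref{tot}). As $R$ is its own center, its automorphism space is discrete. So $\mathrm{Sep}(C)$ is $1$-truncated.

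We next check, as in \cite{To}, that $\mathrm{Sep}$ preserves a filtered colimit $C=\colim\,C_{i}$ of ring spectra. Let $R\in\mathrm{Sep}(C)$. Morphisms $R\to R'$ are $R$-$R'$-bimodule structures on $R'$, and such a bimodule is compact if and only if it is compact over $R'$. So $R$ is a compact associative algebra, and it comes from a compact $C_{i}$-algebra $R_{i}$. The diagonal bimodule of $R_{i}$ is compact, so $R_{i}$ is separable for large $i$.

By compactness of $R_{i}$, the left regular module $R$ descends to an $R_{i}$-module $M_{i}$ which is perfect over $C_{i}$. By separability $M_{i}$ is compact over $R_{i}$. It becomes isomorphic to $R_{i}$ over $C$, and therefore already at a finite stage. Thus $R_{i}$ is dualizable for large $i$, and homotopy commutativity descends as well. Full faithfulness follows from the compactness of the objects of $\mathrm{Sep}(C_{i})$.

Hence $\mathrm{Sep}$ is finitary on $A$-algebras. For commutative $C$, it is the space of dualizable separable commutative $C$-algebras \cite{Ra1}. A $G$-Galois extension is an object of this $1$-groupoid with a $G$-action, such that two morphisms between dualizable objects are invertible. Tensoring their cones with $P$ shows that this condition descends to a finite stage of a filtered colimit. \qed

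\begin{cor}\label{quotient}
Let $G$ be admissible, and let $C\to T$ be a $G$-Galois extension of $A$-algebras. If $T$ is \'etale over $A$, then so is $C$. In particular $A^{X}$ is \'etale for every $n$-finite $p$-space $X$.
\end{cor}

\pf Given an extension of groups $G'\to G\to G''$, the morphisms $C\to T^{hG'}\to T$ are Galois for $G''$ and $G'$. This is checked after base change to $T$. We may therefore assume that $G$ is as in Proposition \ref{galfin}.

Base change of $T$ defines a morphism $Y_{C}\to\Gal_{G}$, whose fiber over $T'$ is $Y_{T}(T')^{hG}$. The base is finitary and uniformly truncated. So are the fibers, since $BG$ has finite skeleta. Thus $C$ is compact and truncated. For the last statement, apply this to $A^{X_{j}}\to A$ for each component $X_{j}$ of $X$. \qed

\end{subsection}
\end{section}

\begin{section}{From points to rings}

This section is the technical core of the paper. It gives two criteria by which a property of a formal ring can be tested on Lubin--Tate theories.

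\begin{subsection}{Two criteria}

\begin{thm}\label{nakayama}
Let $B$ be a compact idempotent $A$-algebra with $B_{x}\neq 0$ at every point. Then $A\simeq B$.
\end{thm}

\begin{thm}\label{clopen}
Let $W\subset|A|$ be constructible. Consider all morphisms of rings $A\to E(O)$, with $O$ a perfect valuation ring, whose generic and closed points both lie in $|A|$. Suppose that these two points are always both in $W$ or both outside $W$. Then $W$ is cut out by an idempotent of $\pi_{0}A$.
\end{thm}

We prove the two theorems together. In the first case, let $I$ be the fiber of $A\to B$. Choose $m\geq 2$ such that $B$ is a compact $\mathbb{E}_{m}$-algebra (Proposition \ref{model}), and call an $\mathbb{E}_{m}$-algebra $Q$ in $\C_{A}$ \textit{split} if $I\otimes Q=0$.

In the second case, take $m=2$ and choose a stratification for which $W$ is a union of strata. Call $Q$ \textit{split} if $\pi_{0}Q$ contains an idempotent which restricts to $1$ on the strata in $W$ and to $0$ on the others. Such an idempotent is unique.

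In both cases we must show that $A$ is split. Both situations are stable under base change. We call $Q$ \textit{descendable} if $J^{\otimes t}\otimes P\to P$ is null for some $t$, where $J$ is the fiber of $A\to Q$.

\begin{lem}\label{split}
Let $Q$ be split, and let $J$ be the fiber of $A\to Q$.
\begin{enumerate}
\item An $\mathbb{E}_{m}$-algebra $Q'$ which receives a unit-preserving morphism of modules from $Q$ is split.
\item If $Q$ is a filtered colimit of $\mathbb{E}_{m}$-algebras, then one of them is split.
\item Each $A/J^{\otimes k}$ is a split $\mathbb{E}_{m}$-algebra. If $Q$ is descendable, then $A$ is split.
\item Suppose that $J^{\otimes k}=\colim\,M_{i}$ is a filtered colimit. Then for some $i$, every $\mathbb{E}_{m}$-algebra $Q'$ for which $M_{i}\to A\to Q'$ is null is split.
\end{enumerate}
\end{lem}

\pf (1) In the first case, $Q'$ is a retract of $Q\otimes Q'$. In the second case, the image $e\in\pi_{0}Q'$ of the idempotent restricts to the required values on the strata. So inverting $e(1-e)$ gives zero in $\C_{A}$, and $Q'\simeq Q'[e^{-1}]\times Q'[(1-e)^{-1}]$.

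(2) In the first case, being split means receiving an $\mathbb{E}_{m}$-morphism from $B$. For the second case, recall that the set of idempotents is a limit-preserving functor of an $\mathbb{E}_{2}$-ring. It is finitary on $\C_{A}$ by (\ref{tot}). The conditions on the strata say that finitely many algebras vanish, and this is detected at a finite stage.

(3) The module $A/J^{\otimes k}$ is the limit of the $\mathbb{E}_{m}$-algebras $Q^{\otimes U}$, for $\emptyset\neq U\subset\{1,\dots,k\}$. These are split, and in the second case their idempotents are compatible by uniqueness. So the limit is split. If $Q$ is descendable, then $-\otimes Q$ is conservative, also on each stratum, and $A\simeq\lim_{k}A/J^{\otimes k}$. The claim follows in both cases.

(4) Let $Q(M)$ be the free $\mathbb{E}_{m}$-algebra with a nullhomotopy of $M\to A\to Q(M)$. Then $Q(J^{\otimes k})=\colim\,Q(M_{i})$ receives a unit-preserving morphism of modules from $A/J^{\otimes k}$. Apply (3), (1) and (2). \qed

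\end{subsection}

\begin{subsection}{Elementary morphisms}

Call a morphism of algebras $A\to A'$ \textit{good} if, in either situation, $A$ is split whenever $A'$ is. By Lemma \ref{split} (2), good morphisms are closed under transfinite composition.

\begin{lem}\label{MU}
The morphism $A\to A\otimes MU\otimes E$ is good.
\end{lem}

\pf A $T(n)$-local $MU$-module is $K(n)$-local. By the Hopkins--Ravenel theorem \cite[Ch. 8]{Rav}, $L_{n}V$ lies in the thick ideal generated by $E$. So $A\otimes MU\to A\otimes MU\otimes E$ is descendable, hence good.

It remains to treat $A\to A\otimes MU$. We work $p$-locally. Let $J$ be the fiber of $\mathbb{S}\to MU$, and let $M$ be a finite skeleton of $J^{\otimes(m+2)}$, of dimension $d$. Let $Q$ be the free $\mathbb{E}_{m}$-ring with a nullhomotopy of $M\to\mathbb{S}\to Q$, and let $N$ be the fiber of its unit. By Lemma \ref{split} (3) and (4), it is enough to show that $N^{\otimes t}\to\mathbb{S}$ is null for some $t$. Put $\varepsilon=1/(2(d+m+1))$.

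There are a finite spectrum $Z$ of type $0$ and a constant $c$ such that the Adams--Novikov $E_{2}$-term of $Z\otimes Z^{\vee}$ vanishes in stem $a$ and filtration $s>\varepsilon a+c$. We recall the argument, which goes back to Hopkins and Smith. Smith's construction \cite[App. C]{Rav}, applied to a large complex projective space, gives a non-zero $Z$ with even cells whose cohomology is free over any prescribed finite subalgebra of the Hopf algebra of reduced powers. Modules with this property have vanishing lines of arbitrarily small slope \cite{MW}. The algebraic Novikov spectral sequence transfers such a line to the Adams--Novikov $E_{2}$-term.

We now use $MU$-synthetic spectra \cite{Ps}, graded by stem and filtration. The categorical suspension raises the stem by $1$ and lowers the filtration by $1$. By the $\tau$-Bockstein spectral sequence \cite[\S 9]{BHS}, the bigraded homotopy groups of $\nu(Z\otimes Z^{\vee})$ vanish for $s>\varepsilon a+c$.

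The fiber of $\nu\mathbb{S}\to\nu MU$ has all its cells in filtration $1$. So $M\to\mathbb{S}$ lifts to a morphism $\widetilde{M}\to\nu\mathbb{S}$, where $\widetilde{M}$ has cells of filtration $m+2$ and stem at most $d$. The corresponding free quotient $\widetilde{Q}$ is filtered, with graded pieces
$$\big(\mathrm{Conf}_{k}(\mathbb{R}^{m})_{+}\otimes(\Sigma\widetilde{M})^{\otimes k}\big)_{h\Sigma_{k}}.$$
The unordered configuration space has dimension $mk$. So the $k$-th piece has cells of filtration at least $k(m+1)-mk=k$ and of stem at most $k(d+m+1)$.

Thus the cells of the fiber $\widetilde{N}$ of the unit satisfy $s\geq 1$ and $s\geq 2\varepsilon a$. Those of $\widetilde{N}^{\otimes t}$ then satisfy $s\geq\varepsilon a+t/2$. For $t>2c$, every morphism $\widetilde{N}^{\otimes t}\to\nu(Z\otimes Z^{\vee})$ is therefore null. Inverting $\tau$, we find that $N^{\otimes t}\otimes Z\to Z$ is null. The sphere lies in the thick subcategory generated by $Z$ \cite{HS}, so the claim follows after increasing $t$. \qed

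\begin{lem}\label{steps}
Let $A$ be a formal ring over $E$. The following morphisms are good.
\begin{enumerate}
\item Any base change $A\to A'$ of the morphism $g$ of Theorem \ref{null}.
\item The morphism $A\to A\mm y$, where $y\in\pi_{0}A$ maps to zero in $\pi_{0}E_{x}$ for every point $x$.
\item The morphism $A\to A\mm y$, for any $y\in\pi_{1}A$.
\end{enumerate}
\end{lem}

\pf (1) The perfection of a polynomial ring is free over it, with $1$ as a basis element. So $g$ has a module retraction, and Lemma \ref{split} (1) applies.

(2) Choose polynomial generators $z_{1},z_{2},\dots$ of $\pi_{0}E\{z\}$ in the augmentation ideal. Each $E\{z\}/z_{i}$ is even, so $z_{i}$ acts on it by zero and it has a right unital multiplication. Let $Q_{k}$ be the base change of $E\{z\}/(z_{1},\dots,z_{k})$ along $z\mapsto y$, and let $J_{k}$ be the fiber of $A\to Q_{k}$. We have $A\mm y\simeq\colim\,Q_{k}$ in $\C_{A}$.

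All the $z_{i}$ vanish at all points of $A$, so $Q_{k}\otimes P$ has full support and generates $\C_{A}^{\omega}$. As $J_{k}\otimes Q_{k}\to Q_{k}$ is null, some $J_{k}^{\otimes t}\otimes P\to P$ is null. By Theorem \ref{burklund}, $A/J_{k}^{\otimes(m+1)}$ is therefore a descendable $\mathbb{E}_{m}$-algebra. If $A\mm y$ is split, this algebra is split for large $k$ by Lemma \ref{split} (4). So $A$ is split.

(3) Let $R$ be the free $E$-algebra on a class of degree $1$. Then $E\otimes_{R}E$ is free on a class of degree $2$, so its weight components are finite, free and even. The weight filtration thus builds $E$ from $R$ by attaching $R$-cells of even degree. Hence the fiber $J$ of $A\to A\mm y$ has only odd cells. We can then write $J^{\otimes 2}=\colim\,M_{k}$, where $M_{0}=0$ and $M_{k+1}$ is obtained from $M_{k}$ by attaching one even cell. The morphism $J\to A$ is null at every point, because every point factors through $A\mm y$.

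We construct algebras $A=A_{0}\to A_{1}\to\cdots$, with compatible nullhomotopies of $M_{k}\to A_{k}$. The obstruction to extending the $k$-th nullhomotopy over $M_{k+1}$ is an element $y_{k}\in\pi_{*}A_{k}$ of even degree. At a point $x$ of $A_{k}$, the morphism $M_{k+1}\to E_{x}$ is null. Its nullhomotopy on $M_{k}$ is unique up to homotopy, since $M_{k}$ has even cells and $E_{x}$ is even. So $y_{k}$ vanishes at every point.

Put $A_{k+1}=A_{k}\mm y_{k}$. By (2) and periodicity, $A\to A_{\infty}=\colim\,A_{k}$ is good. Also $A_{\infty}$ receives a unit-preserving morphism of modules from $A/J^{\otimes 2}$. If $A\mm y$ is split, then so is $A_{\infty}$ by Lemma \ref{split} (3) and (1), and hence so is $A$. \qed

\end{subsection}

\begin{subsection}{Proof of the criteria}

By Lemma \ref{MU} we may assume that $A$ is an $E$-algebra. The small object arguments below have length $\omega_{1}$. We carry them out in $T(n)$-local rings and then complete at $P$.

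\medskip

\noindent\textit{Proof of Theorem \ref{nakayama}:} Base changes of the morphism $f$ of Theorem \ref{null} are conservative on modules, so they reflect the vanishing of $I$. Apply the small object argument to $f$, to $g$, and to the killing of $\pi_{1}$. By Lemma \ref{steps} and Theorem \ref{null} (4), we are reduced to the completion of $E(R)$, where $R$ is perfect of Krull dimension zero.

The local rings of $R$ are fields. At each of them $I\otimes P$ vanishes, because a non-zero idempotent algebra over $E(L)$ is $E(L)$ itself. So the $R$-module $\pi_{*}(\kappa(R)\otimes I\otimes P)$ has zero stalks, and $I=0$. \qed

\noindent\textit{Proof of Theorem \ref{clopen}:} Apply the small object argument to the three kinds of morphisms in Lemma \ref{steps}. In (2) we kill the elements which vanish under all morphisms to rings $E(L)$. We obtain a ring $A'$ whose completion is good over $A$.

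Every morphism from an intermediate stage to some $E(L)$ extends to $A'$. So $\pi_{0}A'$ injects into a product of rings $\pi_{0}E(L_{i})$. The extension property along $g$ gives a morphism $E(R')\to A'$ which is surjective on $\pi_{0}$. Let $R$ be the image of $R'$ in $\prod L_{i}$. Then
$$\pi_{0}A'\simeq W(R)[[u_{1},\dots,u_{n-1}]],$$
where $W(R)$ denotes Witt vectors. Since $A'$ is even, Theorem \ref{null} (1) gives $A'\simeq E(R)$.

Every specialization in $\Spec R$ is realized by a perfect valuation ring. By Lemma \ref{val}, the support of $P$ in $\Spec R$ is stable under specialization. By hypothesis, so are the inverse images of $W$ and of $|A|\setminus W$. These two sets are constructible, hence closed, and they are disjoint.

Choose an element of $R$ equal to $1$ on the first and to $0$ on the second, and lift it to $e\in\pi_{0}E(R)$. Inverting $e(1-e)$ in the completion gives an algebra without points, which is zero. The resulting product decomposition shows that the completion is split. \qed

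\begin{cor}\label{pointwise}
A morphism $B\to B'$ of \'etale $A$-algebras which is an equivalence at every point of $A$ is an equivalence.
\end{cor}

\pf Replacing $A$ by $B$, we may assume that $B=A$. Suppose that $B'$ is $k$-truncated. For $k\leq -1$ use Theorem \ref{nakayama}. Otherwise $B'\otimes B'\to B'$ is $(k-1)$-truncated and is an equivalence at all points. By induction it is an equivalence. So $B'$ is idempotent, and Theorem \ref{nakayama} applies again. \qed

\begin{cor}\label{open}
Let $R$ be the perfection of a finitely generated $L$-algebra. The support of a compact idempotent $E(R)$-algebra $B$ is open in $\Spec R$.
\end{cor}

\pf The support is constructible, so we need only show that it is stable under generization. We may replace $R$ by the completed perfection $O$ of a discrete valuation ring, and assume that the closed point $s$ lies in the support. For $S=\{s\}$, the underlying ring of $E(O)_{S}$ is $E(O)$. Theorem \ref{nakayama} then gives a morphism $B\to B_{S}\simeq E(O)$. So the generic point lies in the support. \qed

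\end{subsection}
\end{section}

\begin{section}{The structure of \'etale algebras}

We now prove the analogs of the first two parts of Theorem \ref{classical}.

\begin{subsection}{\'Etale algebras over a point}

\begin{thm}\label{point}
The functor $X\mapsto E(L)^{X}$ is an anti-equivalence from $n$-finite $p$-spaces to \'etale algebras over the formal ring $E(L)$. Its inverse is $B\mapsto Y_{B}(E(L))$.
\end{thm}

\pf Write $A=E(L)$. The algebras $A^{X}$ are \'etale by Corollary \ref{quotient}, and the functor is fully faithful by \cite{HL} and \cite[\S 1.2]{BSY}. Let $B$ be \'etale and $k$-truncated, and put $Y=Y_{B}(A)$. We prove by induction on $k$ that $Y$ is an $n$-finite $p$-space and that $B\simeq A^{Y}$. The case $k=-2$ is clear.

\medskip

\textsf{Step 1: the components of $Y$.} Let $y\in Y$ and $G=\Omega_{y}Y$. The algebra $A\otimes_{B}A$ is \'etale and $(k-1)$-truncated. So $G$ is $\pi$-finite and $A\otimes_{B}A\simeq A^{G}$.

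If a space $U$ is $K(n)$-acyclic, then $A^{U}\simeq A$, so every map $U\to Y$ is null. Applied to mod $\ell$ Moore spaces, for primes $\ell\neq p$, this shows that the homotopy groups of the component $BG\subset Y$ are $p$-groups. Applied to the acyclic spaces $K(\pi,j)$, with $\pi$ finite and $j>n$, it shows that the top homotopy group of $BG$ has degree at most $n$. Thus $BG$ is an $n$-finite $p$-space.

The morphism $B\to A^{BG}=A^{hG}$ is \'etale, and
$$A^{BG}\otimes_{B}A\simeq(A^{G})^{hG}\simeq A.$$
Taking fixed points once more shows that $A^{BG}$ is idempotent over $B$. Since $A^{BG}\to A$ is faithful, Proposition \ref{smith} shows that its support is the single class $[y]\in|B|$. In particular $\{[y]\}$ is constructible.

\medskip

\textsf{Step 2: the points of $B$.} Let $R$ be a perfect $L$-algebra. By compactness, a morphism $B\to E(R)$ factors through $E(R')$, where $R'\subset R$ is the perfection of a finitely generated subalgebra. By Corollary \ref{open}, the inverse image of each $[y]$ is open in $\Spec R'$, and hence in $\Spec R$.

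Suppose that $R$ is a field. Then $R'$ is a domain and has an $L$-point, which defines some $y\in Y$. The inverse image of $[y]$ is open and non-empty, so it contains the generic point. Thus the constructible sets $\{[y]\}$ cover $|B|$. As $|B|$ is compact, it is finite.

Taking for $R$ a valuation ring, we now see that each $\{[y]\}$ satisfies the hypothesis of Theorem \ref{clopen}.

\medskip

\textsf{Step 3: conclusion.} The algebra $B$ is therefore a finite product of algebras $B_{[y]}$, each with one point. By Theorem \ref{nakayama}, the idempotent morphism $B_{[y]}\to A^{BG}$ is an equivalence. Finally, if $[y]=[y']$, the corresponding tensor product $A\otimes_{B}A$ is non-zero. It maps to $A$ by Theorem \ref{null} (2), so $y$ and $y'$ lie in the same component of $Y$. Hence $B\simeq A^{Y}$. \qed

For an \'etale algebra $B$ over any formal ring, we call $Y_{x}=Y_{B}(E_{x})$ its \textit{fiber} at the point $x$. By the theorem, it is unchanged by extension of the field.

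\end{subsection}

\begin{subsection}{Stratification}

\begin{lem}\label{separate}
Let $B$ be an \'etale $A$-algebra, and let $W\subset|B|$ be constructible. There is a stratification of $A$ such that, over each stratum $S$, the set $W$ is cut out by an idempotent of $\pi_{0}B_{S}$.
\end{lem}

\pf By compactness of $|A|$, it is enough to find such a locally closed set $S$ containing a given point $x$. Suppose that there is none. Then for each $S\ni x$, Theorem \ref{clopen} gives a morphism $B\to E(O_{S})$ whose generic and closed points lie over $S$, with exactly one of them in $W$. Take an ultraproduct along the directed set of all such $S$. We obtain a perfect valuation ring $O$ and a morphism $B\to E(O)$ whose points $\eta$ and $s$ both lie over $x$, with exactly one of them in $W$.

By Proposition \ref{smith} and Lemma \ref{val}, $\kappa(O)\otimes_{A}M$ has free homotopy groups for every perfect $A$-module $M$. Let $C=E(O)\otimes_{A}E_{x}$. Writing $E_{x}$ as a filtered colimit of perfect modules, we see that $\pi_{*}(C/\m)$ is flat over $O$. The ring $C$ is non-zero at $s$.

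Now $C$ is an algebra over $B_{x}=\prod_{j}E_{x}^{Y_{j}}$, where the $Y_{j}$ are the components of $Y_{x}$. So $C$ splits into factors $C_{j}$. Some $C_{j}$ is non-zero at $s$, and by flatness it is non-zero at $\eta$. The algebra $E_{x}^{Y_{j}}$ has a single class of points. Thus $s$ and $\eta$ have the same class in $|B|$, which is a contradiction. \qed

\begin{thm}\label{structure}
Let $B$ be an \'etale algebra over a formal ring $A$. There is a stratification of $A$ such that, for each stratum $S$, there are an $n$-finite $p$-space $X$ and an $\mathrm{Aut}(X)$-Galois extension $A_{S}\to T$ with $T\otimes B_{S}\simeq T^{X}$.
\end{thm}

\pf The fiber at an ultraproduct of points is the ultraproduct of the fibers, and it is $\pi$-finite. So the number of components of $Y_{x}$ and the orders of its homotopy groups are bounded independently of $x$. Only finitely many homotopy types occur. By (\ref{los}), each of them occurs on a constructible set. After stratifying, we may assume that all fibers are equivalent to one space $X$.

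The group $G=\mathrm{Aut}(X)$ is admissible. It acts on the algebra $X\otimes B$, which corepresents $\Map(X,Y_{B}(-))$. This algebra is \'etale, because $Y_{B}$ is truncated and $X$ has finite skeleta. Its points over $x$ are the maps $X\to Y_{x}$. By (\ref{los}), the equivalences form a constructible set $W$.

By Lemma \ref{separate}, we may stratify further and assume that $W$ defines a factor $T$ of $X\otimes B$. This factor is \'etale and $G$-invariant, and its fiber at $x$ is the $G$-torsor of equivalences $X\simeq Y_{x}$.

Evaluation and the action give morphisms
$$T\otimes B\longrightarrow T^{X}\qquad\text{and}\qquad T\otimes T\longrightarrow T^{G}.$$
Their sources and targets are \'etale over $T$, by Corollary \ref{quotient}. By Theorem \ref{point} they are equivalences at every point of $T$. By Corollary \ref{pointwise} they are equivalences.

It remains to show that $A'=T^{hG}$ is $A$. We have $A'\otimes T\simeq(T^{G})^{hG}\simeq T$, and hence $A'\otimes A'\simeq A'$. So $A'$ is idempotent and $A'\to T$ is $G$-Galois. By Corollary \ref{quotient}, $A'$ is compact. It is non-zero at every point, since $T$ is. Theorem \ref{nakayama} gives $A\simeq A'$. \qed

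\begin{cor}
Every \'etale algebra $B$ over a formal ring is $n$-truncated, and this bound is sharp. The morphism $B\to\mathrm{THH}(B/A)$ is an equivalence in $\C_{A}$ if and only if all fibers of $B$ are discrete.
\end{cor}

\pf Apply Corollary \ref{pointwise} and Theorem \ref{point} to $B\to S^{n+1}\otimes B$ and to $B\to S^{1}\otimes B$. \qed

\end{subsection}
\end{section}

\begin{section}{\'Etale descent in $K$-theory}

For a formal ring $A$ we set $F(A)=L_{T(n+1)}K(\C_{A}^{\omega})$. This is a $K$-theory with supports. We first prove Galois descent for $F$, and then apply the structure theorem. We use the following results.

\begin{itemize}
\item \textit{Purity} \cite{LMMT,CMNN2}. The functor $L_{T(n+1)}K$ inverts the $T(n)\oplus T(n+1)$-equivalences of associative rings. It vanishes on stable $\infty$-categories killed by $V$. On connective associative rings it agrees with $L_{T(n+1)}\mathrm{TC}$.
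\item \textit{Descent for $p$-groups} \cite[Thm. A]{BMCSY}. If a $\pi$-finite $p$-group $G$ acts on an $L_{n}^{f}$-local idempotent complete stable $\infty$-category $\mathcal{D}$, then
$$L_{T(n+1)}K(\mathcal{D}^{hG})\simeq(L_{T(n+1)}K(\mathcal{D}))^{hG}.$$
\end{itemize}

\begin{subsection}{A concentration argument}

Let $G$ be a finite group, and let $O^{p}(G)$ be its smallest normal subgroup of $p$-power index. Recall from \cite{Dr} that each subgroup $H$ with $O^{p}(H)=H$ defines an idempotent $e_{H}$ of the $p$-local Burnside ring of $G$. Its number of fixed points under a subgroup $G'$ is $1$ if $O^{p}(G')$ is conjugate to $H$, and $0$ otherwise. In the factor defined by $e_{1}$, every $G$-set of cardinality prime to $p$ is a unit.

For a ring $R$ with $G$-action we set
$$\Phi(R)=L_{T(n+1)}K(R\rtimes G)=L_{T(n+1)}K(\Perf(R)_{hG}).$$
A finite $G$-set $U$ acts on $\Phi(R)$ through the equivariant functor $M\mapsto\bigoplus_{U}M$. This defines an action of the Burnside ring in the homotopy category.

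If $A\to T$ is $G$-Galois, then $\C_{A}^{\omega}\simeq(\C_{T}^{\omega})_{hG}$ by \S\ref{review}. So there is a fiber sequence, compatible with these actions,
\begin{equation}\label{fib}
F(A)\longrightarrow\Phi(T)\longrightarrow\Phi(T[P^{-1}]).
\end{equation}
The $G$-set $G/G'$ acts on $F(A)$ by tensoring with $T^{hG'}$.

\begin{prop}\label{conc}
For a Galois extension $A\to T$ of formal rings with finite group $G$, the idempotent $e_{1}$ acts as the identity on $\pi_{*}F(A)$.
\end{prop}

\pf We argue by induction on the order of $G$.

\medskip

\textsf{Step 1.} Let $N=(1-e_{1})\pi_{*}F(A)$. For a proper subgroup $G'$, the action of $G/G'$ factors through $F(A)\to F(T^{hG'})$, which kills $N$ by induction. So each element of the Burnside ring acts on $N$ through its number of $G$-fixed points. In particular $e_{H}$ acts as the identity on $N$, where $H=O^{p}(G)$.

If $H=1$ we are done. Otherwise, by (\ref{fib}), it is enough to show that $e_{H}\Phi(T)\simeq e_{H}\Phi(T[P^{-1}])$.

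\medskip

\textsf{Step 2.} For a group $\Gamma$ acting on a ring $R$, write $R_{\Gamma}$ for the colimit over $B\Gamma$ in \textit{commutative rings}. Let $R$ be a $p$-local ring with $G$-action. We claim that $e_{H}\Phi(R)=0$ unless $H$ is cyclic of order prime to $p$, and that in this case
$$e_{H}\Phi(R)\simeq e_{H}\Phi(R_{H}).$$

By purity we may replace $R$ by its connective cover, and $K$ by $\mathrm{TC}$. The idempotent $e_{H}$ splits $\mathrm{THH}(R\rtimes G)$ as a cyclotomic spectrum, so it is enough to prove the claim for $\mathrm{THH}$. We use the standard decomposition over the free loop space of $BG$ (see \cite{CCRY}):
$$\mathrm{THH}(R\rtimes G)\simeq\bigoplus_{[g]}\mathrm{THH}(R;R^{g})_{hZ(g)}.$$
Here $R^{g}$ is the bimodule twisted by $g$, and $Z(g)$ is the centralizer of $g$.

The underlying local system on the free loop space is natural for equivariant functors. A $G$-set $U$ acts on its stalk $\mathrm{THH}(R;R^{g})$ by the trace of $g$ on $\mathbb{S}[U]$, which is the number of fixed points of $g$. So $e_{H}$ selects the summands for which $H$ is the prime-to-$p$ part of $\langle g\rangle$. This proves the vanishing statement.

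Fix such a $g$, and let $\Gamma=\mathbb{Z}\times H$ act on $R$ through $(a,h)\mapsto g^{a}h$. The morphism $\mathrm{THH}(R;R^{g})\to\mathrm{THH}(R_{H};R_{H}^{g})$ is the morphism of connective rings $R_{\mathbb{Z}}\to R_{\Gamma}$. Both rings have the same $\pi_{0}$, namely $\overline{R}=\pi_{0}R/(ga-a\mid a\in\pi_{0}R)$.

After base change to $\overline{R}$, the morphism on cotangent complexes is $M_{h\mathbb{Z}}\to M_{h\Gamma}$. Here $M=\mathbb{L}_{R}\otimes_{R}\overline{R}$, and $\Gamma$ acts through $\langle g\rangle$. Since $|H|$ is invertible, we have $M=M_{hH}\oplus M'$ with $M'_{hH}=0$. Some power $g^{j}$ generates $H$, and $g^{j}-1$ is invertible on $\pi_{*}M'$. Hence so is $g-1$, and $M'_{h\mathbb{Z}}=0$.

Thus $M_{h\mathbb{Z}}\simeq M_{h\Gamma}$. By connectivity, the relative cotangent complex of $R_{\mathbb{Z}}\to R_{\Gamma}$ vanishes. So this morphism is an equivalence \cite[Cor. 7.4.3.4]{HA}, and the claim is proved.

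\medskip

\textsf{Step 3.} We may now assume that $H\neq 1$ has order prime to $p$. Suppose that some morphism $T_{H}\to E(L)$ does not kill $P$. It is a homotopy $H$-fixed point of $\Map(T,E(L))$. Over the corresponding component of $\Map(A,E(L))$, this space is a principal $G$-bundle. So the inclusion $BH\to BG$ factors through $\Map(A,E(L))$. This is impossible: $BH$ is $K(n)$-acyclic, so every map from it to this space is null.

By Theorem \ref{null} (3), $T_{H}\otimes P=0$. Hence $T_{H}\simeq T_{H}[P^{-1}]\simeq(T[P^{-1}])_{H}$. Applying Step 2 to $T$ and to $T[P^{-1}]$ finishes the proof. \qed

\begin{thm}\label{galois}
Let $G$ be admissible, and let $A\to T$ be a $G$-Galois extension of formal rings. Then $\theta_{A}:F(A)\to F(T)^{hG}$ is an equivalence.
\end{thm}

\pf Factoring the extension through the fixed points of the identity component, we may assume that $G$ is either a $\pi$-finite $p$-group or a finite group.

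In the first case, $(\C_{T}^{\omega})^{hG}$ consists of the $M\in\C_{A}$ for which $M\otimes T$ is compact. For such an $M$, the functor
$$\mathrm{map}(M\otimes V,-)\simeq V^{\vee}\otimes\mathrm{map}_{T}(M\otimes T,-\otimes T)^{hG}$$
preserves colimits, since $(-)^{hG}$ preserves $T(n)$-local colimits. So $M\otimes V$ is compact, and the quotient $(\C_{T}^{\omega})^{hG}/\C_{A}^{\omega}$ is killed by $V$. Purity and descent for $p$-groups give the result.

In the second case, let $G_{p}$ be a Sylow $p$-subgroup and put $A'=T^{hG_{p}}$. Over $A'$ the extension is induced from a $G_{p}$-Galois extension, so $\theta_{A'}$ is an equivalence by the first case. Since $A'$ is dualizable, extension and restriction of scalars give morphisms of arrows $\theta_{A}\to\theta_{A'}\to\theta_{A}$. Their composite is induced by tensoring with $A'$.

On $F(T)$ this is multiplication by the index of $G_{p}$, which is invertible. On $F(A)$ it is the action of $G/G_{p}$, which is invertible by Proposition \ref{conc}. So $\theta_{A}$ is a retract of an equivalence. \qed

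\end{subsection}

\begin{subsection}{The descent theorem}

\begin{thm}\label{descent}
For $n\geq 1$, the functors
$$A\mapsto L_{T(n+1)}K(L_{T(n)}A)\qquad\text{and}\qquad A\mapsto L_{K(n+1)}K(L_{T(n)}A)$$
satisfy \v{C}ech descent for all \'etale coverings of commutative $\mathbb{S}$-algebras. On $T(n+1)$-acyclic rings they agree with $L_{T(n+1)}K$ and $L_{K(n+1)}K$.
\end{thm}

\pf The last assertion is purity. Purity also identifies the first functor with $F(L_{T(n)}-)$, since the quotient $\Perf(A)/\mathrm{thick}(A\otimes V)$ is killed by $V$. Both functors preserve finite products, so we may consider a covering by a single morphism.

By Corollary \ref{restrict}, its $T(n)$-localization $A\to B$ is an \'etale morphism of formal rings. The covering is conservative, so it does not kill $E_{x}/\m$ for any point $x$. Hence all fibers of $B$ are non-empty.

Choose a stratification as in Theorem \ref{structure}. For every $A$-algebra $C$, the sequences (\ref{loc}) give a finite filtration of $F(C)$. It is natural in $C$, and its graded pieces are the $F(C_{S})$. We may therefore replace $A$ by a stratum.

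There is then a $G$-Galois extension $A\to T$, with $G$ admissible, such that $T\otimes B\simeq T^{X}$ for a non-empty space $X$. A point of $X$ gives a retraction $T\otimes B\to T$, so the augmented cosimplicial algebra $T\to T\otimes B^{\otimes(\bullet+1)}$ is split. Applying Theorem \ref{galois} to $A$ and to each $B^{\otimes k}$, we obtain
$$F(A)\simeq F(T)^{hG}\simeq\big(\Tot F(T\otimes B^{\otimes(\bullet+1)})\big)^{hG}\simeq\Tot F(B^{\otimes(\bullet+1)}).$$

Finally, $K(n+1)$-localization of $T(n+1)$-local spectra commutes with limits over $BG$, since these agree with colimits. So Theorem \ref{galois} holds for $L_{K(n+1)}F$, and the same proof applies to the second functor. \qed

\end{subsection}
\end{section}

\begin{thebibliography}{BMCSY}
\small
\bibitem[AR]{AR} C. Ausoni, J. Rognes, \textit{The chromatic red-shift in algebraic $K$-theory}, Enseign. Math. \textbf{54} (2008).
\bibitem[BCSY]{BCSY} T. Barthel, S. Carmeli, T. Schlank, L. Yanovski, \textit{The chromatic Fourier transform}, arXiv:2210.12822.
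\bibitem[BMCSY]{BMCSY} S. Ben-Moshe, S. Carmeli, T. Schlank, L. Yanovski, \textit{Descent and cyclotomic redshift for chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. \textbf{38} (2025).
\bibitem[BR]{BR} A. Berele, A. Regev, \textit{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. \textbf{64} (1987).
\bibitem[Bu]{Bu} R. Burklund, \textit{Multiplicative structures on Moore spectra}, arXiv:2203.14787.
\bibitem[BHLS]{BHLS} R. Burklund, J. Hahn, I. Levy, T. Schlank, \textit{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.
\bibitem[BHS]{BHS} R. Burklund, J. Hahn, A. Senger, \textit{On the boundaries of highly connected, almost closed manifolds}, arXiv:1910.14116.
\bibitem[BSY]{BSY} R. Burklund, T. Schlank, A. Yuan, \textit{The chromatic Nullstellensatz}, arXiv:2207.09929.
\bibitem[CCRY]{CCRY} S. Carmeli, B. Cnossen, M. Ramzi, L. Yanovski, \textit{Characters and transfer maps via categorified traces}, arXiv:2210.17364.
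\bibitem[CSY]{CSY} S. Carmeli, T. Schlank, L. Yanovski, \textit{Ambidexterity in chromatic homotopy theory}, Invent. Math. \textbf{228} (2022).
\bibitem[CM]{CM} D. Clausen, A. Mathew, \textit{Hyperdescent and \'etale $K$-theory}, Invent. Math. \textbf{225} (2021).
\bibitem[CMNN1]{CMNN1} D. Clausen, A. Mathew, N. Naumann, J. Noel, \textit{Descent in algebraic $K$-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. \textbf{22} (2020).
\bibitem[CMNN2]{CMNN2} D. Clausen, A. Mathew, N. Naumann, J. Noel, \textit{Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).
\bibitem[Dr]{Dr} A. Dress, \textit{A characterisation of solvable groups}, Math. Z. \textbf{110} (1969).
\bibitem[HL]{HL} M. Hopkins, J. Lurie, \textit{Ambidexterity in $K(n)$-local stable homotopy theory}, preprint (2013).
\bibitem[HS]{HS} M. Hopkins, J. Smith, \textit{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998).
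\bibitem[Ji]{Ji} Y. Jin, \textit{Chromatic purity of dualizable categories}, arXiv:2609.26497.
\bibitem[Ke]{Ke} S. Keidar, \textit{Chromatic Galois theory}, arXiv:2612.36482.
\bibitem[Ku]{Ku} N. Kuhn, \textit{Localization of Andr\'e--Quillen--Goodwillie towers, and the periodic homology of infinite loopspaces}, Adv. Math. \textbf{201} (2006).
\bibitem[LMMT]{LMMT} M. Land, A. Mathew, L. Meier, G. Tamme, \textit{Purity in chromatically localized algebraic $K$-theory}, arXiv:2001.10425.
\bibitem[HA]{HA} J. Lurie, \textit{Higher Algebra} (2017).
\bibitem[Ma]{Ma} M. Mandell, \textit{$E_{\infty}$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001).
\bibitem[MW]{MW} H. Miller, C. Wilkerson, \textit{Vanishing lines for modules over the Steenrod algebra}, J. Pure Appl. Algebra \textbf{22} (1981).
\bibitem[Ps]{Ps} P. Pstr\c{a}gowski, \textit{Synthetic spectra and the cellular motivic category}, Invent. Math. \textbf{232} (2023).
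\bibitem[Ra1]{Ra1} M. Ramzi, \textit{Separability in homotopical algebra}, arXiv:2305.17236.
\bibitem[Ra2]{Ra2} M. Ramzi, \textit{$K(1)$-local $K$-theory of Azumaya algebras}, arXiv:2509.01516.
\bibitem[Rav]{Rav} D. Ravenel, \textit{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies \textbf{128} (1992).
\bibitem[Ro]{Ro} J. Rognes, \textit{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. \textbf{192} (2008).
\bibitem[St]{St} N. Strickland, \textit{Morava $E$-theory of symmetric groups}, Topology \textbf{37} (1998).
\bibitem[Th1]{Th1} R. Thomason, \textit{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{18} (1985).
\bibitem[Th2]{Th2} R. Thomason, \textit{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992).
\bibitem[To]{To} B. To\"en, \textit{Anneaux de d\'efinition des dg-alg\`ebres propres et lisses}, Bull. Lond. Math. Soc. \textbf{40} (2008).
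\bibitem[TV]{TV} B. To\"en, G. Vezzosi, \textit{Homotopical algebraic geometry I: Topos theory}, Adv. Math. \textbf{193} (2005).
\end{thebibliography}

\end{document}
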